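\documentclass[10pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\Ob}{\mathfrak{Ob}}
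\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mb}{\overline{M}{}'}

\begin{document}

\title[ADHM vortices and symplectic stable pair invariants]{ADHM vortices and stable pair invariants of symplectic Calabi--Yau three-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Pandharipande--Thomas invariants of closed symplectic Calabi--Yau three-folds by counting embedded pseudo-holomorphic curves with weights defined by the ADHM vortex equation, as proposed by Doan and Walpuski. For every $k$, the moduli space of rank $k$ vortices associated with a $k$--rigid real Cauchy--Riemann operator is shown to be compact. We identify its virtual count with a count of stable pairs in a family of algebraic three-folds, and then with the Gromov--Witten contribution of $k$--fold covers. It follows that the weighted count of curves does not depend on the almost complex structure, and that it equals the stable pair invariant when the three-fold is projective.
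\end{abstract}

\maketitle

\section{Introduction}

This article gives a gauge-theoretic definition of the stable pair invariants of a \emph{symplectic Calabi--Yau three-fold}, that is, a closed symplectic six-manifold $(M,\omega)$ with $c_1=0$. Nearly all of the work takes place on a single Riemann surface; the six-manifold returns in the last section.

\subsection{Stable pairs and pseudo-holomorphic curves}
The Pandharipande--Thomas invariants of a projective Calabi--Yau three-fold count one-dimensional sheaves with a section \cite{PT}. By the MNOP correspondence \cite{MNOP}, proved in this generality by Pardon \cite{Par}, they are determined by the Gromov--Witten invariants and hence by the symplectic structure. The same formula assigns numbers to any $(M,\omega)$, but it does not say what they count: a non-integrable almost complex structure $J$ has no useful theory of sheaves.

Doan and Walpuski proposed an answer \cite[Section 7]{DW19}, \cite[Section 1.1]{DW24}. For a generic $J$ there are finitely many embedded $J$--holomorphic curves in each homology class \cite{DW21}. Their number jumps when, as $J$ varies, a curve collapses onto a $k$--fold cover of another. The proposal is to count each curve $\Sigma$, taken with multiplicity $k$, with a weight obtained by counting rank $k$ \emph{ADHM vortices} on $\Sigma$. The weights should jump so as to cancel the collapse, and the total should be the stable pair invariant.

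For primitive classes no collapse occurs and the invariance of curve counts is known \cite{Zin,DW23}. For twice a primitive class, Bai and Swaminathan \cite{BS} defined a different invariant, with a bound on the genus. The result closest to ours is in \cite{DW24}. There the vortex count is constructed for $k=2$, positive genus and self-adjoint operators, shown to be locally constant away from a wall, and conjectured to be the weight of a symplectic Pandharipande--Thomas theory. The weights for $k\geq3$, and the invariance of the total for any $k\geq2$, were left open. We carry out the proposal for all $k$ and all genera.

\subsection{ADHM vortices on a Riemann surface}
Let $\Sigma$ be a closed connected Riemann surface of genus $g$ and $N\to\Sigma$ a complex vector bundle of rank two and degree $2g-2$. A \emph{real Cauchy--Riemann operator} on $N$ is a sum $\fd=\db+\fa$ of a Dolbeault operator and an anti-linear bundle map $\fa\colon N\to\Lambda^{0,1}\otimes N$.

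\begin{defn}
The operator $\fd$ is \emph{$k$--rigid} if $f^*\fd$ is injective for every holomorphic branched cover $f$ of $\Sigma$ of degree at most $k$. It is \emph{super-rigid} if this holds for all $k$.
\end{defn}

The ADHM vortex equation (Definition \ref{defn:vortex}) involves $\fd$, a Hermitian bundle of rank $k$ and degree $d$, and a real parameter $\tau$. Denote its moduli space by $\cM_{k,d}(\fd,\tau)$. It has virtual dimension zero.

\begin{thm}\label{thm:compact}
If $\fd$ is $k$--rigid and $\tau$ is irrational, then $\cM_{k,d}(\fd,\tau)$ is compact and contains no reducible solutions. In particular, it has a virtual count $\#\cM_{k,d}(\fd,\tau)\in\Z$.
\end{thm}

Let $\Mb_h(\Sigma,k)$ be the moduli space of degree $k$ stable maps $f\colon C\to\Sigma$ with $\chi(\cO_C)=1-h$, where $C$ may be disconnected but no connected component is contracted. If $\fd$ is $k$--rigid, the cokernels of $f^*\fd$ form an oriented orbibundle $\Ob$ over it \cite[Theorem 1.2]{Zin}. Set
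\[
\GW_k(\fd;u):=\sum_h u^{2h-2}\int_{[\Mb_h(\Sigma,k)]^{\vir}}e(\Ob).
\]

\begin{thm}\label{thm:local}
Let $\fd$ be $k$--rigid. For each $d$, the count $\#\cM_{k,d}(\fd,\tau)$ takes the same value $w_{k,d}(\fd)$ for all sufficiently large irrational $\tau$. The series
\[
W_k(\fd;q):=\sum_{d\in\Z}w_{k,d}(\fd)\,q^{d+k(1-g)}
\]
is the Laurent expansion of a rational function, and
\[
W_k(\fd;-e^{iu})=\GW_k(\fd;u).
\]
\end{thm}

Thus $W_k$ does not depend on the metrics used to write the equation. It is symmetric under $q\mapsto q^{-1}$, and it changes across every wall exactly as $\GW_k$ does.

\subsection{A symplectic invariant}
For a generic $\omega$--compatible $J$ on $M$, the simple $J$--holomorphic curves are embedded and pairwise disjoint, and the Cauchy--Riemann operator $\fd_\Sigma$ on the normal bundle of each such curve $\Sigma$ is super-rigid \cite{Wen}. Only finitely many of them have area below a given bound \cite{DW21}. We may therefore define $\PT_\nu(M,J;q)\in\Z((q))$, for $\nu\in H_2(M,\Z)$, by
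\begin{equation}\label{eqn:PT}
\sum_\nu\PT_\nu(M,J;q)\,t^\nu:=\prod_{\Sigma}\Big(1+\sum_{k\geq1}W_k(\fd_\Sigma;q)\,t^{k[\Sigma]}\Big).
\end{equation}

\begin{thm}\label{thm:main}
Let $(M,\omega)$ be a symplectic Calabi--Yau three-fold and $J$ as above.
\begin{enumerate}
\item $\PT_\nu(M,J;q)$ is a rational function of $q$. Under $-q=e^{iu}$ it becomes the disconnected Gromov--Witten series of $M$ in the class $\nu$.
\item It is independent of $J$ and invariant under deformations of $\omega$.
\item If $M$ is projective and $\omega$ is a K\"ahler form, it equals the generating series of the stable pair invariants of \cite{PT}.
\end{enumerate}
\end{thm}

\begin{rem}
Since $\fd_\Sigma$ need not be self-adjoint, our equation contains an auxiliary field. We take $\tau$ large in order to include genus zero. We do not compare these conventions term by term with the ones used for $k=2$ in \cite{DW24}.
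\end{rem}

\subsection{The method}
We follow the strategy used by Doan \cite{Doa} to count Seiberg--Witten multi-monopoles on $S^1\times\Sigma$. Non-compactness is caused by Fueter sections. These are excluded by forming a gauge-invariant tensor out of them and showing that its zeroes are isolated. A Hitchin--Kobayashi correspondence then identifies the moduli space with one of holomorphic objects, and the count with an Euler class on the latter. Section \ref{sec:fueter} carries out the first half for all $k$. It relies on the dimension being two, and not on the theorems of \cite{HW,WZ}, which do not cover $k\geq3$.

The second half appears to fail, because $\fd$ is not complex linear and in general cannot be made so without crossing a wall. The remedy is that at the $k$ points of a fibre of $N$ through which a $k$--valued section passes, complex conjugation is close to a polynomial. In section \ref{sec:approx} we use this to replace $\fa$ by a holomorphic non-linear term whose coefficients depend on the solution. For fixed coefficients, the new equation describes stable pairs on an algebraic three-fold fibred over $\Sigma$ (section \ref{sec:hol}). The same replacement can be made in Gromov--Witten theory (section \ref{sec:GW}), and Pardon's theorem for families compares the two answers. No analysis of wall-crossing is needed. The device of letting a three-fold depend on the cycle being counted is modelled on the `graph trick' of \cite{Par}.

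\subsection*{Notation and conventions}
The letter $C$ in an estimate is a constant which, unless stated otherwise, depends only on $\Sigma$, $N$, $\fd$, $k$ and the metrics. $\Delta$ is the non-negative Laplacian. Virtual classes are regarded as rational Borel--Moore homology classes. The symplectic and algebraic virtual classes of spaces of stable maps to a projective manifold agree \cite{LT,Sie99}, and we do not distinguish them.

\section{The ADHM vortex equation}\label{sec:vortex}

In this section we introduce the equation and prove estimates that hold for an arbitrary perturbation.

\subsection{The equation}
Give $\Sigma$ a conformal metric of area $2\pi$. Regard $N$ as a holomorphic bundle by means of $\db$, and choose a Hermitian metric on it for which the degree zero line bundle $\Lambda^{0,1}\otimes\det N$ is flat. Let $E$ be a Hermitian bundle of rank $k$ and degree $d$, and put
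\[
V:=(N\otimes\End E)\oplus E\oplus(E^*\otimes\det N).
\]
Write $\Psi=(\xi,\alpha,\beta)\in V$ and, in a unitary frame of $N$, $\xi=(X,Y)$. The moment map $\mu=(\mu_\R,\mu_\C)$ is
\begin{align*}
\mu_\R(\Psi)&=[X,X^*]+[Y,Y^*]+\alpha\alpha^*-\beta^*\beta\in\End E,\\
\mu_\C(\Psi)&=[X,Y]+\alpha\beta\in\End E\otimes\det N.
\end{align*}
If $\mu(\Psi)=0$, then $\alpha=\beta=0$ and $X$, $Y$ are commuting normal matrices. Their joint spectrum identifies $\mu^{-1}(0)/\mathrm U(k)$ with $\Sym^kN$, the bundle of unordered $k$--tuples in $N$ \cite[Proposition 2.9]{Nak}, \cite[Theorem D.2]{DW19}.

An endomorphism $\phi$ acts by $\phi\Psi=([\phi,\xi],\phi\alpha,-\beta\phi)$. Let $d\mu$ be the derivative of $\mu_\C$ at $\Psi$. The $X$--component of $d\mu^*\phi$ is $[\phi,Y^*]$, and
\begin{equation}\label{eqn:algebra}
\langle\phi\Psi,\Psi\rangle=\tr(\phi\mu_\R),\qquad |d\mu^*\phi|=|\phi^*\Psi|,\qquad |\phi^*\Psi|^2-|\phi\Psi|^2=\tr([\phi,\phi^*]\mu_\R).
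\end{equation}
Extend $\fa$ to $N\otimes\End E$ by $\fa(n\otimes H)=\fa(n)\otimes H^*$.

\begin{defn}\label{defn:vortex}
Let $\epsilon>0$, $\tau\in\R\setminus\Q$ and $\fp\in\Omega^{0,1}(N\otimes\End E)$. For a unitary connection $A$ on $E$, a section $\Psi$ of $V$, and $\phi\in\Omega^{0,1}(\End E\otimes\det N)$ consider
\begin{equation}\label{eqn:vortex}
\left\{\begin{array}{l}
\db_A\Psi+\fp-d\mu^*\phi=0,\\
\mu_\C(\Psi)+\epsilon^2\,\db_A^*\phi=0,\\
\mu_\R(\Psi)+\epsilon^2(i\ast F_A-[\phi,\phi^*]-\tau)=0.
\end{array}\right.
\end{equation}
The \emph{ADHM vortex equation} is the case $\fp=\fa(\xi)$, $\epsilon=1$. The space of its solutions modulo unitary gauge transformations is $\cM_{k,d}(\fd,\tau)$.
\end{defn}

For $\fp=\fa(\xi)$, multiplying $\Psi$ by $\epsilon$ identifies the solutions for $\epsilon=1$ with those for any other $\epsilon$. The field $\phi$ makes the system elliptic modulo gauge; it is the non-abelian form of the auxiliary function in \cite[Section 4]{Doa}.

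With the Coulomb gauge condition, the principal part of the linearisation is the complex linear operator $(\db_A^*,\db_A,\db_A^*)$ acting on $(\dot A^{0,1},\dot\Psi,\dot\phi)$. This orients the determinant line. The complex index is
\[
-\chi(\End E)+\chi(V)-\chi(\End E\otimes\det N)=0.
\]
Hence a compact and open set of irreducible solutions has a \emph{count}, the degree of the localised Euler class of a Fredholm section \cite[Proposition 14]{Bru}. The count is invariant under homotopies with compact zero set. It is unchanged if we first solve some of the equations which are transverse.

\begin{lem}\label{lem:irreducible}
For a solution of \eqref{eqn:vortex} there is no non-zero parallel orthogonal projection $\Pi$ with $\Pi\Psi=0$ and $[\Pi,\phi]=0$. Thus all solutions are irreducible.
\end{lem}
\begin{proof}
Multiply the third equation by $\Pi$, take the trace and integrate. The result is $\deg(\operatorname{im}\Pi)=\tau\rk\Pi$, but $\tau$ is irrational. A non-trivial stabiliser would have such a $\Pi$ among its spectral projections.
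\end{proof}

\subsection{A priori estimates}

\begin{lem}\label{lem:estimates}
Let $(A,\Psi,\phi)$ solve \eqref{eqn:vortex} with $\sup|\Psi|\leq1$. For all small $r>0$,
\begin{gather}
\|\nabla_A\Psi\|_{L^2}+\|\phi\Psi\|_{L^2}+\|\phi^*\Psi\|_{L^2}+\epsilon^{-1}\|\mu(\Psi)\|_{L^2}\leq C(1+\|\fp\|_{L^2}),\label{eqn:energy}\\
\sup|\Psi|^2\leq Cr^{-2}\|\Psi\|_{L^2}^2+C(1+\|\fp\|_{L^4}^2)\,r^{1/2}.\label{eqn:meanvalue}
\end{gather}
Here $C$ depends also on an upper bound for $\epsilon|\tau|$, but not on $d$. Moreover,
\begin{equation}\label{eqn:phi}
\|\db_A\phi\|_{L^2}^2+\|[\phi,\phi^*]\|_{L^2}^2+\epsilon^{-2}\|\phi\Psi\|_{L^2}^2=\|\db_A^*\phi\|_{L^2}^2+\epsilon^{-2}\|\phi^*\Psi\|_{L^2}^2,
\end{equation}
where $\db_A\phi$ is the $(0,1)$--part of $\nabla_A\phi$, with $\phi$ viewed as a section of $\End E$ twisted by a flat line bundle.
\end{lem}
\begin{proof}
For a function $\chi\geq0$ expand $2\int\chi|\fp|^2=2\int\chi|\db_A\Psi-d\mu^*\phi|^2$. Apply the Weitzenb\"ock formula to $|\db_A\Psi|^2$ and \eqref{eqn:algebra} to $|d\mu^*\phi|^2$. In the cross term use $d\mu(\db_A\Psi)=\db_A\mu_\C$ and $d\mu(\Psi)=2\mu_\C$, and integrate by parts. After substituting the second and third equations we obtain
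\begin{multline*}
\int\chi\Big(|\nabla_A\Psi|^2+|\phi\Psi|^2+|\phi^*\Psi|^2+\frac{|\mu_\R|^2+4|\mu_\C|^2}{\epsilon^2}\Big)+\frac12\int\langle d\chi,d|\Psi|^2\rangle\\
=\int\chi\big(2|\fp|^2+\tau\tr\mu_\R+\langle\mathfrak R\Psi,\Psi\rangle\big)-2\operatorname{Re}\int\langle\db\chi\otimes\Psi,\fp\rangle,
\end{multline*}
where $\mathfrak R$ comes from the curvature of $N$. We have $|\tau\tr\mu_\R|\leq\frac12\epsilon^{-2}|\mu_\R|^2+C\epsilon^2\tau^2$, so $\chi=1$ gives \eqref{eqn:energy}.

For general $\chi$ we get $\Delta|\Psi|^2\leq C(1+|\fp|^2)+d^*\eta$ for a one-form $\eta$ with $|\eta|\leq C|\fp|$. Up to a bounded constant, the right-hand side is $\Delta$ of a function bounded by $C(1+\|\fp\|_{L^4}^2)$ in $W^{1,4}\subset C^{0,1/2}$. Subtract this function from $|\Psi|^2$ and apply the mean value inequality to get \eqref{eqn:meanvalue}.

Finally, $\|\db_A\phi\|_{L^2}^2-\|\db_A^*\phi\|_{L^2}^2=-\int\tr(i\ast F_A[\phi,\phi^*])$. The third equation and \eqref{eqn:algebra} turn this into \eqref{eqn:phi}.
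\end{proof}

\begin{prop}\label{prop:bounded}
Fix $d$, $\epsilon$, $\tau$. Let $\fp$ be a polynomial in the components of $\xi$ and their adjoints, of bounded degree, whose coefficients range over a $C^\infty$--compact set. Then the solutions of \eqref{eqn:vortex} with $\sup|\Psi|\leq1$ form a compact set modulo gauge.
\end{prop}
\begin{proof}
Consider a sequence of solutions. By \eqref{eqn:energy} and \eqref{eqn:phi}, $\nabla_{A_n}\phi_n$ and $[\phi_n,\phi_n^*]$ are bounded in $L^2$, and therefore so is $F_{A_n}$. After gauge transformations, a subsequence of $(A_n,\Psi_n)$ converges weakly in $W^{1,2}$ to some $(A,\Psi)$. If $\phi_n$ is bounded in $L^2$, elliptic bootstrapping finishes the proof.

Otherwise $\hat\phi_n=\phi_n/\|\phi_n\|_{L^2}$ subconverges in every $L^p$, $p<\infty$, to a parallel normal $\hat\phi\neq0$ with $\hat\phi\Psi=\hat\phi^*\Psi=0$. The projection $\Pi$ onto its image is $Q(\hat\phi)$ for a polynomial $Q$ whose coefficients are parallel sections of powers of the flat line bundle. Since $\tr(Q(\hat\phi_n)[\phi_n,\phi_n^*])=0$, we can multiply the third equation by $Q(\hat\phi_n)$, integrate the trace, and pass to the limit. This gives $\deg(\operatorname{im}\Pi)=\tau\rk\Pi$, which is impossible.
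\end{proof}

\section{Fueter sections and compactness}\label{sec:fueter}

We now show that a sequence of approximate solutions produces a $k$--valued solution of $\fd v=0$, and that $k$--rigidity rules these out.

\subsection{A holomorphic description of Fueter sections}
For $v=[v_1,\dots,v_k]\in\Sym^kN$ put $|v|^2=\sum|v_i|^2$, and define the \emph{power sums} $t_m(v)=\sum v_i^m$ in the symmetric algebra of $N$. The map $(t_1,\dots,t_k)$ is proper and injective.

\begin{defn}
A \emph{Fueter section} is a bounded measurable section $v$ of $\Sym^kN$ such that, weakly,
\begin{equation}\label{eqn:fueter}
\db\, t_m(v)=-m\sum_iv_i^{m-1}\fa(v_i)\qquad(1\leq m\leq k).
\end{equation}
\end{defn}

\begin{prop}\label{prop:nofueter}
If $\fd$ is $k$--rigid, then every Fueter section is zero.
\end{prop}

The tensor $\gamma$ below takes the place of $\alpha\otimes\beta$ in \cite[Section 6]{Doa}. For $k=2$ compare \cite{DW24}.

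\begin{proof}
By \eqref{eqn:fueter}, $t_m(v)\in W^{1,p}$ for all $p<\infty$, so $v$ is continuous. The elementary symmetric functions of the differences $v_a-v_b$, $a\neq b$, are polynomials in the power sums. Let $\gamma$ be the last one that does not vanish identically, and $j\geq0$ its degree. The symmetric algebra has no zero divisors. Therefore at most $j$ differences are non-zero at any point, and $U=\{\gamma\neq0\}$ is the set where exactly $j$ are.

It follows that locally on $U$ the section $v$ consists of continuous sections $s_c$ with distinct values and constant multiplicities $n_c$. If $\sum_cn_cs_c^{m-1}\delta_c=0$ for $m=1,\dots,k$, then all $\delta_c$ vanish: apply a linear form separating the $s_c$ and use the Vandermonde determinant. So the map from $(s_c)$ to the power sums is a holomorphic immersion, and $s_c\in W^{1,p}$. By \eqref{eqn:fueter} and the same observation, $\fd s_c=0$.

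On $U$, $\gamma$ is a product of nowhere vanishing solutions $s_c-s_{c'}$, so $|\db\gamma|\leq C|\gamma|$. This also holds almost everywhere off $U$, because $\gamma\in W^{1,p}$ vanishes there. By the Carleman similarity principle \cite[Section 2.3]{MS}, $\Sigma\setminus U$ is finite. The distinct values of $v$ thus form a covering of $U$ that completes to a branched cover $f$ of $\Sigma$ of degree at most $k$. The tautological section of $f^*N$ is bounded and is annihilated by $f^*\fd$ away from finitely many points, hence everywhere. By $k$--rigidity it is zero.
\end{proof}

\subsection{Limits of approximate solutions}
From now on a \emph{cover} is a degree $k$ holomorphic map $f\colon C\to\Sigma$ from a compact nodal curve with no contracted connected component. A section $s$ of $f^*N$ induces a continuous section $v$ of $\Sym^kN$, and we write $\|s\|=\|v\|=\sup|v|$. Away from finitely many points of $\Sigma$, $s$ is locally a $k$--tuple of sections of $N$, its \emph{sheets}. We measure $\db s$ on the sheets using the metric of $\Sigma$. If $s$ is holomorphic on the contracted components, then it is locally constant on them, and $\sup_C|s|\leq\|s\|$.

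\begin{prop}\label{prop:limit}
Let $\fd$ be $k$--rigid, and let $\fa_n$ be anti-linear bundle maps converging weakly-$*$ in $L^\infty$ to $\fa$. Neither of the following exists:
\begin{enumerate}
\item a sequence of covers and sections $s_n$ with $\|s_n\|=1$ and $\db s_n+\fa_n(s_n)\to0$ in $L^4$;
\item a sequence of solutions of \eqref{eqn:vortex}, of arbitrary degrees, with $\epsilon_n\to0$, $\epsilon_n|\tau_n|\leq1$, $\sup|\Psi_n|=1$ and $\fp_n-\fa_n(\xi_n)\to0$ in $L^4$.
\end{enumerate}
\end{prop}
\begin{proof}
In each case we construct a non-zero Fueter section, contradicting Proposition \ref{prop:nofueter}.

In case (1) the power sums are bounded in $W^{1,4}$. A subsequence of the induced sections of $\Sym^kN$ therefore converges uniformly to some $v$ with $\|v\|=1$, and \eqref{eqn:fueter} holds in the limit.

In case (2) define $t_m(\xi)$ by $\ell\mapsto\tr(\ell(\xi)^m)$ for $\ell\in N^*$. If $\ell(\xi)=X$ in a unitary frame, the first equation gives
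\begin{equation}\label{eqn:traces}
\big(\db\,t_m(\xi)\big)(\ell)=m\tr\big(X^{m-1}[\phi,Y^*]\big)-m\tr\big(X^{m-1}\ell(\fp)\big).
\end{equation}
By \eqref{eqn:energy}, $t_m(\xi_n)$ is bounded in $W^{1,2}$ and $\mu(\Psi_n)\to0$ in $L^2$. Along a subsequence both converge almost everywhere. Hence the $\mathrm U(k)$--orbit of $\Psi_n$ converges almost everywhere to a section $v$ of $\Sym^kN$. By \eqref{eqn:meanvalue}, $\|\Psi_n\|_{L^2}$ is bounded below, so $v\neq0$. Continuous invariant functions of $\Psi_n$ converge in every $L^p$, $p<\infty$, so the last term in \eqref{eqn:traces} converges weakly to the right-hand side of \eqref{eqn:fueter}.

It remains to show that the term containing $\phi$ tends to zero in $L^1$. We claim that for every $\eta>0$
\begin{equation}\label{eqn:claim}
|\tr(X^{m-1}[\phi,Y^*])|\leq\eta\,(|\phi\Psi|+|\phi^*\Psi|)
\end{equation}
on a neighbourhood of $\mu^{-1}(0)\cap\{|\Psi|\leq1\}$, for all $\phi$. The inequality holds everywhere with $C$ in place of $\eta$, and $\Psi_n$ lies outside the neighbourhood on a set whose measure tends to zero. So the claim and \eqref{eqn:energy} will finish the proof.

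Fix $\Psi_0\in\mu^{-1}(0)$. Choose $\ell'\in N^*$ whose real part separates the distinct joint eigenvalues $(x_c,y_c)$ of $\xi_0$. For $\Psi$ near $\Psi_0$ let $H=\ell'(\xi)+\ell'(\xi)^*$, and let $\Pi_c$ be the spectral projections of $H$ onto the corresponding clusters of eigenvalues. As $\Psi\to\Psi_0$,
\[
X^{m-1}=\sum_cx_c^{m-1}\Pi_c+o(1),\qquad[Y^*,\Pi_c]=o(1).
\]
The spectral gap gives $|[\phi,\Pi_c]|\leq C(\Psi_0)|[\phi,H]|$, and $|[\phi,H]|$ is bounded by a multiple of $|\phi\Psi|+|\phi^*\Psi|$. Since $[Y^*,\Pi_c]$ is off-diagonal with respect to $\Pi_c$,
\[
|\tr(\Pi_c[\phi,Y^*])|=|\tr(\phi[Y^*,\Pi_c])|\leq|[\phi,\Pi_c]|\,|[Y^*,\Pi_c]|.
\]
This proves \eqref{eqn:claim} near $\Psi_0$, and the claim follows by compactness.
\end{proof}

\subsection{Proof of Theorem \ref{thm:compact}}
If $\sup|\Psi_n|\to\infty$ along a sequence in $\cM_{k,d}(\fd,\tau)$, rescale by $\epsilon_n=1/\sup|\Psi_n|$. This contradicts Proposition \ref{prop:limit}(2) with $\fa_n=\fa$. So $\Psi$ is uniformly bounded, and the theorem follows from Proposition \ref{prop:bounded}, after one rescaling, and Lemma \ref{lem:irreducible}. \qed

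\section{An algebraic approximation}\label{sec:approx}

In this section and the next two, $\fd$ is $k$--rigid. We associate with it a sequence of enumerative problems in algebraic geometry, indexed by $n$.

\subsection{Two approximation lemmas}
Fix a point $p_0\in\Sigma$.

\begin{lem}\label{lem:discs}
For every small $r>0$ there are finitely many disjoint closed discs $U_j=\{|z_j|\leq r\}\subset\Sigma\setminus\{p_0\}$ with centres $p_j$, linear coordinates $(x_j,y_j)$ on $N|_{U_j}$, and smooth functions $\kappa_j$ on $U_j$ with the following properties.
\begin{enumerate}
\item Up to adding constants to the $z_j$, the coordinates $z_j,x_j,y_j$ are restrictions of rational ones from a finite list independent of $r$. They are uniformly comparable with the given metrics.
\item $\kappa_j$ is zero near $p_j$ and equal to a constant $c_j$ near $\partial U_j$. The forms $\rho_j:=z_j^{-1}\db\kappa_j$ satisfy $|\rho_j|\leq C$.
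\item $\sum_j\rho_j\,\bar x_j\,\partial_{y_j}$ converges to $\fa$ weakly-$*$ in $L^\infty$ as $r\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
The tensors $e\otimes\bar e$ span $\C^2\otimes\overline{\C}{}^2$. Equivalently, the maps $\bar x\,\partial_y$, for varying linear coordinates $(x,y)$, span the anti-linear endomorphisms of $\C^2$. Using a partition of unity, write $\fa$ as a sum of $m_0$ terms $a\,d\bar z\,\bar x\,\partial_y$. Here $z,x,y$ are rational and $a$ is compactly supported in a patch on which they are coordinates.

Divide $\Sigma$ into cells of diameter $O(r)$, each large enough to contain $m_0$ disjoint discs of radius $r$ avoiding $p_0$. In each cell use one disc for each term whose support meets the cell. Take $\kappa_j=c_j\kappa(|z_j|^2/r^2)$, where $\kappa$ is a fixed function equal to $0$ near $0$ and $1$ near $1$. Then $\rho_j=c_jr^{-2}\kappa'(|z_j|^2/r^2)\,d\bar z_j$, and its coefficient has integral $\pi c_j$. Choose $\pi c_j$ to be the integral of $a$ over the cell, so that $c_j=O(r^2)$.
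\end{proof}

Write $X_j=x_j(\xi)$ and $Y_j=y_j(\xi)$, and fix $C_0$ so that $|X_j|\leq C_0|\xi|$. Let $\sigma(X)\in\C^k$ be the coefficients of the characteristic polynomial of a $k\times k$ matrix $X$.

\begin{lem}\label{lem:poly}
For every $n\geq1$ there are a constant $C_n\geq n$ and a smooth compactly supported map $\sigma\mapsto P_\sigma$, from $\C^k$ to polynomials of degree less than $k$, such that for all $\sigma$ and all $|X|\leq C_0$
\[
|P_\sigma(X)|\leq C_n,\qquad|P_\sigma(X)-X^*|\leq\tfrac1n+C_n\big(|[X,X^*]|+|\sigma-\sigma(X)|\big).
\]
\end{lem}
\begin{proof}
Given $\sigma_0$, take the Lagrange polynomial equal to $\bar x$ at each distinct root $x$ of the monic polynomial with coefficients $\sigma_0$. For $\sigma$ near $\sigma_0$ it is close to $\bar x$ at the roots corresponding to $\sigma$. A partition of unity gives $P_\sigma$ with $|P_{\sigma(X)}(X)-X^*|<1/n$ for all normal $X$ with $|X|\leq C_0$. The estimates follow by compactness.
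\end{proof}

For each large $n$ apply Lemma \ref{lem:discs} with a radius $r_n\leq C_n^{-6}$, and set $\fa_n=\sum_j\rho_j\bar x_j\partial_{y_j}$. We mostly omit $n$ from the notation for the objects built from these choices.

\subsection{A family of three-folds}
Let $B$ be the vector space of tuples $b=(b_j)$ of polynomials of degree less than $k$, one for each disc. Define
\[
\fp_b(\xi):=\sum_j\rho_j\,b_j(X_j)\,\partial_{y_j},\qquad\bb(\xi):=(P_{\sigma_j})_j\in B,
\]
where $\sigma_j$ is the average of $\sigma(X_j)$ over $U_j$. The map $\bb$ is bounded and invariant under complex gauge transformations. The formula for $\bb$ applies equally to sections of $\Sym^kN$, and both formulae apply to sections over covers, by means of diagonal matrices.

Glue the total space of $N$ over $\Sigma\setminus\{p_j\}_j$ to the trivial $\C^2$--bundle with coordinates $(x_j,y_j')$ over a small Zariski neighbourhood of each $p_j$ by
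\begin{equation}\label{eqn:gluing}
y_j'=y_j+c_j\,b_j(x_j)/z_j.
\end{equation}
We obtain a smooth affine morphism $\varpi\colon\cX\to\Sigma\times B$, and so a family $\cX\to B$ of smooth quasi-projective three-folds $\cX_b$. Their canonical bundles are pulled back from $K_\Sigma\otimes\det N^*$ and have degree zero on every compact curve.

Over $U_j$ the formula $y_j'=y_j+\kappa_jb_j(x_j)/z_j$ defines a fibrewise biholomorphic diffeomorphism from $N$ to $\cX_b$, which we extend by the identity. Under it, holomorphic lifts of a cover to $\cX_b$ are the solutions of
\[
\db s+\fp_b(s)=0.
\]

\begin{lem}\label{lem:sheets}
If $s$ is a section over a cover with $\|s\|\leq1$ and $|\db s|\leq CC_n$, then $\sigma(x_j(s))$ varies by at most $CC_n^{-2}$ over $U_j$, and $|\fp_{\bb(s)}(s)-\fa_n(s)|\leq C/n$.
\end{lem}
\begin{proof}
The power sums are bounded by $CC_n$ in $W^{1,4}\subset C^{0,1/2}$, and $C_nr_n^{1/2}\leq C_n^{-2}$. Now use Lemma \ref{lem:poly}.
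\end{proof}

Let $\cZ$ be the space of compact effective one-cycles in the fibres $\cX_b$ which have degree $k$ over $\Sigma$. We write its points as $(b,v)$, with $v$ the induced section of $\Sym^kN$. Cycles of this degree lying in a compact subset of $\cX$ have bounded volume. By Bishop's theorem, the set where $b=\bb(v)$ and $\|v\|\leq1$ is compact. Normalising the components of a cycle gives a cover with a section. So by Lemma \ref{lem:sheets} and Proposition \ref{prop:limit}(1), this set contains no point with $\|v\|=1$ once $n$ is large.

\begin{defn}
For large $n$, let $\theta_n\in H^{2\dim B}_c(\cZ)$ be the pull-back of the generator of $H^{2\dim B}(B,B\setminus0)$ under the map $b-\bb(v)$ on $\{\|v\|<1\}$, extended by zero.
\end{defn}

Let $\cP_d$ be the moduli space of stable pairs on the fibres of $\cX\to B$ with support of degree $k$ and Euler characteristic $d+k(1-g)$. Let $\Mb_h(\cX/B,k)$ be the analogous space of stable maps. Both are proper over $\cZ$ and have virtual dimension $\dim B$. We use the following case of Pardon's theorem, which holds for every compactly supported class on the cycle space of a smooth family of three-folds in which $c_1$ vanishes on all curves.

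\begin{thm}[{\cite[Section 1.4]{Par}}]\label{thm:pardon}
The series $\PT(\theta_n)=\sum_d\langle\theta_n,[\cP_d]^{\vir}\rangle\,q^{d+k(1-g)}$ is the Laurent expansion of a rational function. Its expansion under $-q=e^{iu}$ is
\[
\GW(\theta_n)=\sum_h\langle\theta_n,[\Mb_h(\cX/B,k)]^{\vir}\rangle\,u^{2h-2}.
\]
\end{thm}

\section{A holomorphic description of the count}\label{sec:hol}

The purpose of this section is to prove the following.

\begin{prop}\label{prop:PT}
There is $n_0$ such that for all $n\geq n_0$, all $d$, and all irrational $\tau$ larger than a constant depending on $n$ and $d$,
\[
\#\cM_{k,d}(\fd,\tau)=\langle\theta_n,[\cP_d]^{\vir}\rangle.
\]
\end{prop}

\subsection{Deforming the equation}

\begin{lem}\label{lem:homotopy}
There is $n_0$ with the following property. For all $n\geq n_0$, $d$ and $\tau$, and all sufficiently small $\epsilon$, equation \eqref{eqn:vortex} with
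\[
\fp=(1-\lambda)\,\fa(\xi)+\lambda\,\fp_{\bb(\xi)}(\xi),\qquad\lambda\in[0,1],
\]
has no solution with $\sup|\Psi|=1$.
\end{lem}
\begin{proof}
Suppose that for infinitely many $n$ there are $d$, $\tau$ admitting such solutions with arbitrarily small $\epsilon$. Since $|\fp|\leq CC_n$, estimate \eqref{eqn:energy} gives $\|\nabla_A\Psi\|_{L^2}\leq CC_n$ and $\|\mu\|_{L^2}\leq C\epsilon C_n$. The commutator $[X_j,X_j^*]$ vanishes on $\mu^{-1}(0)$. We can therefore pick $\epsilon_n\leq1/n$ with $\epsilon_n|\tau|\leq1$ and so small that these commutators have $L^4$--norm at most $C_n^{-2}$ on $\bigcup U_j$. By the Sobolev--Poincar\'e inequality on each disc, the $L^4$--norm of $\sigma(X_j)-\sigma_j$ on $\bigcup U_j$ is at most $Cr_n^{1/2}C_n\leq CC_n^{-2}$. Lemma \ref{lem:poly} now gives
\[
\|\fp_{\bb(\xi)}(\xi)-\fa_n(\xi)\|_{L^4}\leq C/n.
\]
As $(1-\lambda_n)\fa+\lambda_n\fa_n$ converges weakly-$*$ to $\fa$, this contradicts Proposition \ref{prop:limit}(2).
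\end{proof}

Fix $n\geq n_0$, large enough for $\theta_n$ to be defined, and fix $d$. In the rest of the section constants may depend on $n$, $d$ and $\tau$. For $\lambda=0$ and small $\epsilon$, all solutions have $\sup|\Psi|<1$ by Theorem \ref{thm:compact}. By Lemma \ref{lem:homotopy} and Proposition \ref{prop:bounded}, $\#\cM_{k,d}(\fd,\tau)$ is thus the count of solutions for $\lambda=1$ with $\sup|\Psi|<1$.

To analyse these, put
\[
\fs(b,A,\Psi):=\big(\db_A\Psi+\fp_b(\xi),\ \mu_\C(\Psi)\big),\qquad\cD(w,m):=\db_Am-d\mu(w).
\]
Because $[X_j,b_j(X_j)]=0$, we have $\cD\fs=0$ identically. The first two equations in \eqref{eqn:vortex} read $\fs+\cD^*\phi=0$, with $b=\bb(\xi)$ and the adjoint taken for the weight $\epsilon^{-2}$ on $m$. Hence $\fs=0$ and $\cD^*\phi=0$. By \eqref{eqn:phi}, $\phi$ is parallel and normal, and $\phi\Psi=\phi^*\Psi=0$. Lemma \ref{lem:irreducible}, applied to the projection onto its image, gives $\phi=0$. We are left with
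\begin{equation}\label{eqn:reduced}
\fs(b,A,\Psi)=0,\qquad b=\bb(\xi),\qquad\mu_\R(\Psi)+\epsilon^2(i\ast F_A-\tau)=0.
\end{equation}

\subsection{Stable pairs}
Set $Y_j'=Y_j+\kappa_jb_j(X_j)/z_j$. A solution of $\fs=0$ is then a holomorphic bundle $E$ with holomorphic $\alpha$, $\beta$ and, for each chart of $\cX_b$, a pair of holomorphic endomorphisms. The pairs are related by the transition maps of $\cX_b$ and satisfy $\mu_\C=0$. Call the solution \emph{cyclic} if $\alpha$ generates $E$ under $\xi$ at a generic point of $\Sigma$. The next lemma extends to $\cX$ a result of Diaconescu \cite{Dia}.

\begin{lem}\label{lem:pairs}
Over any base scheme, families of cyclic solutions of $\fs=0$ have $\beta=0$ and are equivalent to families of stable pairs in $\cP_d$.
\end{lem}
\begin{proof}
At matrices $(X,Y,\alpha,\beta)$ with $\alpha$ cyclic, $d\mu^*$ is injective, since an endomorphism commuting with $X$, $Y$ and killing $\alpha$ is zero. So the scheme $\mu_\C^{-1}(0)$ is smooth there, and $\beta$ vanishes on it by \cite[Proposition 2.8]{Nak}. In a family, $\beta$ therefore vanishes on an open set that is dense in every fibre, hence everywhere by flatness.

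The endomorphisms now commute and define a sheaf $\cF$ on $\cX$ with $\varpi_*\cF=E$. It is flat over the base, pure of dimension one on each fibre, and $\alpha$ is a section with zero-dimensional cokernel. Conversely, the support of a stable pair is finite over $\Sigma$, because $\varpi$ is affine. So $\varpi_*\cF$ is flat over the base and torsion-free on each fibre, that is, locally free.
\end{proof}

The support cycle $v$ of $\cF$ is the joint spectrum of $\xi$. Simultaneous triangularisation shows that $\bb(\xi)=\bb(v)$ and $\|v\|\leq\sup|\xi|$.

Let $N^+$ be the holomorphic bundle whose sections are those of $N$ with $y_j$ allowed a simple pole at each $p_j$, and fix a metric on it. A solution of $\fs=0$ defines a holomorphic section $\xi^+$ of $N^+\otimes\End E$. It equals $\xi$ outside the discs and $(X_j,\,Y_j'-c_jb_j(X_j)/z_j)$ on $U_j$. Away from the $p_j$, $\xi$ and $\xi^+$ generate the same algebra.

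A bundle of rank at most $k$ generated generically by a section under $\xi^+$ receives a generically surjective map from $\bigoplus_{m<k}((N^+)^*)^{\otimes m}$. A fixed twist of this sum is globally generated. So all such bundles have degree at least $-d_0$, for a constant $d_0\geq0$ depending only on $N^+$ and $k$. From now on assume
\[
\tau>\max(0,\,d+d_0).
\]

Suppose that the last equation of \eqref{eqn:reduced} holds, and that $E'\subset E$ is a holomorphic subbundle containing $\alpha$ and preserved by the endomorphisms. The Chern--Weil formula gives $\deg(E/E')\geq\tau\rk(E/E')$. Consequently
\begin{equation}\label{eqn:chernweil}
\deg E'\geq-d_0\quad\Longrightarrow\quad E'=E.
\end{equation}
Applying this to the saturation of the subsheaf generated by $\alpha$, we see that solutions of \eqref{eqn:reduced} are cyclic. Those with $\sup|\Psi|<1$ therefore give points of the compact set
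\[
\cK:=\{b=\bb(v),\ \|v\|<1\}\subset\cP_d.
\]

\begin{lem}\label{lem:HK}
For small $\epsilon$, this map from solutions of \eqref{eqn:reduced} with $\sup|\Psi|<1$, modulo unitary gauge, to $\cK$ is a bijection.
\end{lem}
\begin{proof}
Injectivity is the usual consequence of the convexity of the Kempf--Ness functional, since cyclic solutions have trivial stabiliser. For surjectivity, fix a point of $\cK$ and put
\[
w_\lambda=(\lambda\xi,\ (1-\lambda)\xi^+,\ \alpha),\qquad\lambda\in[0,1].
\]
We solve
\begin{equation}\label{eqn:lambda}
\mu_\R(w_\lambda)+\epsilon^2(i\ast F_A-\tau)=0
\end{equation}
in the complex gauge orbit of $(A,w_\lambda)$ by the continuity method. Here $\mu_\R$ includes the commutators of all four endomorphisms with their adjoints.

\setcounter{step}{0}
\begin{step}An a priori estimate.\end{step}
The argument follows Simpson's bound for a Higgs field by its eigenvalues \cite{Sim}. Suppose that the endomorphisms in $w$ commute and that $\mu_\R(w)=0$. Taking the trace gives $\alpha=0$, and triangularising shows that the endomorphisms are simultaneously unitarily diagonalisable. By homogeneity and compactness, for every $\eta>0$ and all commuting $w$,
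\begin{equation}\label{eqn:spectral}
|w|^2\leq(1+\eta)|\spec w|^2+C_\eta|\mu_\R(w)|,
\end{equation}
where $\spec w$ is the joint spectrum. Choose $L\geq1$ with $|\spec w_\lambda|\leq L$ on $\cK\times[0,1]$.

Since $X_j=x_j(\lambda\xi)+x_j((1-\lambda)\xi^+)$, the derivative $\db_Aw_\lambda$ is a polynomial in $w_\lambda$ with uniformly bounded smooth coefficients. It vanishes for $\lambda=0$. At a maximum of $|w|$, for $w=w_\lambda$ solving \eqref{eqn:lambda}, the Weitzenb\"ock formula gives
\[
|\nabla_Aw|^2+\epsilon^{-2}|\mu_\R(w)|^2\leq C|w|^2+2|\db_A^*\db_Aw|\,|w|.
\]
The last term is at most $Q(|w|)(1+|\nabla_Aw|)$ for a fixed polynomial $Q$. So at this point $|\mu_\R(w)|\leq\epsilon\,Q_1(|w|)$ for another fixed polynomial $Q_1$, and $|\mu_\R(w)|\leq C\epsilon|w|$ if $\lambda=0$. By \eqref{eqn:spectral}, for small $\epsilon$ and uniformly on $\cK$:
\begin{itemize}
\item $\sup|w_\lambda|\neq2L$ for all $\lambda$, and $\sup|w_0|<2L$;
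\item if $\sup|w_1|<2L$, then $\sup|w_1|<1$, because $\max_\cK\|v\|<1$.
\end{itemize}

\begin{step}The continuity method.\end{step}
For $\lambda=0$ the data is holomorphic and has no infinitesimal automorphisms. By the Hitchin--Kobayashi correspondence of \cite{BGM}, \eqref{eqn:lambda} is solvable if two conditions hold:
\begin{itemize}
\item $\deg E'<\tau\rk E'$ for every non-zero invariant subbundle $E'$;
\item $\deg(E/E')>\tau\rk(E/E')$ for every proper invariant subbundle containing $\alpha$.
\end{itemize}
The second is vacuous by cyclicity. The first holds since $\deg E'=d-\deg(E/E')\leq d+d_0$.

Let $I$ be the set of $\lambda$ for which there is a solution with $\sup|w_\lambda|<2L$. It contains $0$. It is open, because by cyclicity the linearisation in the direction of Hermitian gauge transformations is a positive operator.

Suppose $\lambda_i\in I$ converges to $\lambda$. The fields and curvatures are bounded, so modulo unitary gauge a subsequence of the solutions converges smoothly to some $(A',w')$. The complex gauge transformations $g_i$ that produce them are holomorphic maps. If they were unbounded, a rescaled limit would be a non-zero homomorphism intertwining the endomorphisms and killing $\alpha$, contrary to cyclicity. Hence $g_i$ subconverges to a homomorphism $g$ carrying $(A,w_\lambda)$ to $(A',w')$. Its image has degree at least $-d_0$, so it has full rank by \eqref{eqn:chernweil}, whose proof applies equally to \eqref{eqn:lambda}. The degrees being equal, $g$ is an isomorphism. With Step 1 this shows $\lambda\in I$.

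Thus $1\in I$, and the solution for $\lambda=1$ has $\sup|\Psi|<1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:PT}}
It remains to compare the virtual classes in a neighbourhood of $\cK$.

\setcounter{step}{0}
\begin{step}Reduction to a holomorphic Fredholm section.\end{step}
By cyclicity $\cD^*$ is injective near $\cK$, so $\cD$ is surjective. Solutions near $\cK$ then have $\phi=0$ whatever the coefficient of $[\phi,\phi^*]$, and we remove this term by a homotopy. The third equation is transverse. Its solutions modulo unitary gauge form a complex Hilbert manifold $\cB$, locally modelled on slices for the complex gauge group.

Since $\fs$ lies in $\ker\cD$ and $\cD^*\phi$ in the orthogonal complement, the equation $\cD^*\phi=0$ splits off transversally. Treat $b$ as an independent variable. The count becomes that of the zeroes of $(\fs,\,b-\bb)$ on $B\times\cB$, where $\fs$ is a holomorphic Fredholm section of the holomorphic bundle $\ker\cD$, with the complex orientation.

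Near $\cK$ the zero space of $\fs$ is isomorphic to an open subspace $\cP'$ of $\cP_d$. Indeed, the universal family gives a holomorphic map from $\cP'$ to it. This map is bijective on points over Artinian bases by Lemma \ref{lem:pairs}, hence a local isomorphism, and it is bijective on $\cK$ by Lemma \ref{lem:HK}. So the count is the pairing of $\theta_n$ with the localised Euler class $e(\fs)$ on $\cP'$.

\begin{step}A finite-dimensional model.\end{step}
Let $V_A$ denote $V$ with the holomorphic structure $\db_A$. Choose $m$ so that, near $\cK$, $V_A(mp_0)$ is globally generated and has no $H^1$. The spaces $O=H^0(V_A(mp_0))^{\oplus l}$ form a holomorphic vector bundle. Any forms $\omega_1,\dots,\omega_l\in\Omega^{0,1}(\cO(-mp_0))$ define a holomorphic bundle map
\[
\iota\colon O\to\Omega^{0,1}(V),\qquad(e_i)\mapsto\sum\omega_ie_i.
\]
As the $\omega_i$ vary, the images span $\Omega^{0,1}(V)$. By compactness of $\cK$ and surjectivity of $\cD$, we can choose finitely many of them so that near $\cK$:
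\begin{itemize}
\item the equation $\db_A\Psi+\fp_b(\xi)=\iota(e)$ is transverse, and so defines a finite-dimensional complex manifold $\cY$ in the total space of $O\to B\times\cB$;
\item the operator $(e',m')\mapsto\cD(\iota(e'),m')$ is surjective, so its kernel is a holomorphic bundle $\cH$ of finite rank.
\end{itemize}
The section $(\fs,e)$ of $\ker\cD\oplus O$ has the same localised Euler class as $\fs$. The quotient of this bundle by $\cH$ is $\Omega^{0,1}(V)$, and the section induced in the quotient cuts out $\cY$. Hence $e(\fs)$ is the localised Euler class of the holomorphic section $(e,\mu_\C)$ of $\cH\to\cY$:
\[
e(\fs)=\big\{c(\cH)\cap s(\cP',\cY)\big\}_{\dim B}=\big\{c(\cH-T\cY)\cap c_F(\cP')\big\}_{\dim B}.
\]
Here $c_F(\cP')=c(T\cY)\cap s(\cP',\cY)$ is Fulton's canonical class. It does not depend on the embedding in a complex manifold; see \cite[Example 4.2.6]{Ful} and, for complex spaces, \cite[Section 3]{Bru}.

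\begin{step}Comparing the virtual tangent bundles.\end{step}
The scheme $\cP_d$ is quasi-projective, so Siebert's formula \cite[Theorem 4.6]{Sie04} gives
\[
[\cP_d]^{\vir}=\{c(-T^{\vir})\cap c_F(\cP_d)\}_{\dim B}.
\]
We must show that $T^{\vir}$ and $T\cY-\cH$ have the same Chern character. Both contain the trivial summand $B$, which we discard. By construction, $T\cY-\cH$ is then the index along $\Sigma$ of
\begin{equation}\label{eqn:index}
E+E^*\otimes\det N-\End E\otimes(1-N+\det N).
\end{equation}
The class $T^{\vir}$ is the push-forward to $\cP_d$ of $\cF+\cF^\vee-\cF^\vee\otimes\cF$ \cite{PT}. Topologically $\varpi$ is the projection of the vector bundle $N$, and $\varpi_*\cF=E$. By the Grothendieck--Riemann--Roch theorem and the Thom isomorphism, we may compute Chern characters as though $\cF$ were $E$ placed on the zero section. The Koszul resolution then shows that $\cF^\vee$ pushes forward to $E^*\otimes\det N$, and $\cF^\vee\otimes\cF$ to $\End E\otimes(1-N+\det N)$. This agrees with \eqref{eqn:index}. Therefore $e(\fs)$ is the restriction of $[\cP_d]^{\vir}$ to $\cP'$. \qed

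\section{Comparison with Gromov--Witten theory}\label{sec:GW}

We now undo the approximation on the Gromov--Witten side. On a cover the sheets can be treated separately, and this allows us to return to a linear equation.

\begin{prop}\label{prop:GW}
For each $h$ and all sufficiently large $n$,
\[
\langle\theta_n,[\Mb_h(\cX/B,k)]^{\vir}\rangle=\int_{[\Mb_h(\Sigma,k)]^{\vir}}e(\Ob).
\]
\end{prop}

\begin{proof}
\setcounter{step}{0}
\begin{step}Reduction to a smooth base.\end{step}
The fibres of $\varpi$ are affine, so a stable map to $\cX_b$ is a stable map $f$ to $\Sigma$ together with a section of $f^*\cX_b$. The space of sections has its standard perfect obstruction theory relative to $\Mb_h(\Sigma,k)\times B$. The associated virtual pull-back takes $[\Mb_h(\Sigma,k)]^{\vir}\times[B]$ to $[\Mb_h(\cX/B,k)]^{\vir}$, and virtual pull-backs commute with proper push-forward and base change \cite{Man}.

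Write $[\Mb_h(\Sigma,k)]^{\vir}$ as a rational combination of images of smooth projective varieties $T$ of dimension $-\chi(f^*N)$. These are independent of $n$. It suffices to prove the formula with $[\Mb_h(\Sigma,k)]^{\vir}$ replaced by one such $[T]$. Let $\pi\colon\cC\to T$ and $f\colon\cC\to\Sigma$ be the corresponding family of covers.

\begin{step}Enlarging the family.\end{step}
Choose a vector bundle $R\to T$ and a surjection $R\boxtimes\cO(-mp_0)\to(\pi,f)_*\cO_\cC$. Each element of $R_t$ defines a function on $C_t$ that is holomorphic away from $f_t^{-1}(p_0)$. Let $\cR$ be the direct sum of copies of $R$, one for each disc. For $(\zeta,b)\in\cR\times B$ replace $b_j(x_j)$ by $b_j(x_j)+\zeta_j$ in \eqref{eqn:gluing}. This defines an algebraic family of $\C^2$--fibrations over the curves $C_t$. Let $S\to\cR\times B$ be the scheme of their sections, with its virtual class. Its points are the solutions of
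\[
\db s+\fp_b(s)+\rho\zeta=0,\qquad\rho\zeta:=\sum_j\rho_j\zeta_j\partial_{y_j}.
\]
Closed subsets of $S$ on which $\zeta$, $b$ and $\|s\|$ are bounded are compact. Setting $\zeta=0$ recovers the space from Step 1. So the number we want is obtained by imposing the equations $b=\bb(s)$, $\zeta=0$ on $[S]^{\vir}$ within $\{\|s\|<1\}$, that is, by pairing with the corresponding Thom class.

Let $D\subset T\times\Sigma$ be the closed set of $(t,p)$ such that $p=p_0$ or $f_t$ is not \'etale over $p$. It has finite fibres over $T$. Away from $D$, choose a continuous linear right inverse of the evaluation map from $R_t$ to functions on $f_t^{-1}(p)$. Let $\chi_n\colon T\times\Sigma\to[0,1]$ be continuous, zero near $D$, and equal to $1$ outside the $\eta_n$--neighbourhood of $D$. Define the real linear map $s\mapsto\Lambda(s)\in\cR_t$ by letting $\Lambda_j(s)$ be $\chi_n(t,p_j)$ times the lift of the function $\overline{x_j(s)}$ on $f_t^{-1}(p_j)$.

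Let $\eta_n\to0$ slowly enough. Then, whenever $\chi_n(t,p_j)\neq0$, the map $f_t$ is \'etale over $U_j$ and $\Lambda_j(s)$ varies by $o(1)\|s\|$ on each sheet over $U_j$. The total area of the discs with $\chi_n(t,p_j)<1$ tends to zero uniformly in $t$. If $s$ is as in Lemma \ref{lem:sheets}, then $x_j(s)$ also varies by $o(1)$ on each such sheet, because the sheet is connected and the characteristic polynomial varies by $o(1)$. Therefore, uniformly for such $s$,
\begin{equation}\label{eqn:Lambda}
\|\rho\Lambda(s)-\fa_n(s)\|_{L^4}\to0.
\end{equation}

\begin{step}Two homotopies.\end{step}
First deform the equations on $S$ to
\[
b=(1-\lambda)\,\bb(s),\qquad\zeta=\lambda\,\Lambda(s),\qquad\lambda\in[0,1].
\]
A solution with $\|s\|\leq1$ satisfies $|\db s|\leq CC_n$. By Lemma \ref{lem:sheets} and \eqref{eqn:Lambda}, $\db s+\fa_n(s)$ then tends to zero in $L^4$. By Proposition \ref{prop:limit}(1), for large $n$ there is no solution with $\|s\|=1$. So the number we want is obtained by imposing $\zeta=\Lambda(s)$ on the virtual class of $S_0=\{b=0\}$.

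The same argument shows that for large $n$ the operators
\begin{equation}\label{eqn:linear}
\db+\lambda f_t^*\fa+(1-\lambda)\rho\Lambda,\qquad(t,\lambda)\in T\times[0,1],
\end{equation}
are injective. Their cokernels form an oriented bundle over $T\times[0,1]$. To see this, add to $\db+\lambda f_t^*\fa$ a finite rank term, containing $\zeta\mapsto\rho\zeta$, which makes it surjective for all $(t,\lambda)$. As in the construction of $\Ob$, the kernels of the enlarged operators form a vector bundle. The map $\Lambda$ is continuous on this bundle, since it involves only values at smooth points of $C_t$. So \eqref{eqn:linear} reduces to a continuous injective map of finite rank bundles. Consequently $\int_Te(\Ob)$ is the Euler number of the cokernel bundle of $\db+\rho\Lambda$.

\begin{step}The linear problem.\end{step}
Choose an exact sequence $0\to f^*N\to G\to G'\to0$ of vector bundles on $\cC$ with $R^1\pi_*G=0$. For $b=0$ our fibration is a torsor under $f^*N$, depending linearly on $\zeta$. The sections of the induced $G$--torsors are unobstructed and form a vector bundle $\mathcal E^0\to T$, an extension of $\cR$ by $\pi_*G$. The induced $G'$--torsor is trivial, so projection gives a bundle map $\mathcal E^0\to\mathcal E^1:=\pi_*G'$. Its zero scheme is $S_0$, and $[S_0]^{\vir}$ is its localised Euler class.

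Choose a smooth splitting $G=f^*N\oplus G'$, with second fundamental form $\iota$. Then
\[
\mathcal E^0=\{(s,e,\zeta)\ :\ e\in\mathcal E^1,\ \db s+\iota(e)+\rho\zeta=0\}.
\]
The number from Step 3 is the Euler number of the cokernel of the injective real linear bundle map
\[
\mathcal E^0\to\mathcal E^1\oplus\cR,\qquad(s,e,\zeta)\mapsto(e,\ \zeta-\Lambda(s)).
\]
Because $\iota(\mathcal E^1)$ surjects onto $H^1(C_t,f^*N)$, the map $(e,\zeta)\mapsto\iota(e)+\rho\zeta$ identifies this cokernel with that of $\db+\rho\Lambda$. Both are oriented by scaling $\Lambda$ to zero, so the identification preserves orientations. Together with Step 3 this proves the proposition.
\end{proof}

\section{The invariants}

\subsection{Proof of Theorem \ref{thm:local}}
By Proposition \ref{prop:PT} with one fixed large $n$, the count $\#\cM_{k,d}(\fd,\tau)$ is constant for large irrational $\tau$. The same proposition then gives $W_k(\fd;q)=\PT(\theta_n)$ for every large $n$. By Theorem \ref{thm:pardon}, $W_k$ is rational and $W_k(\fd;-e^{iu})=\GW(\theta_n)$ for all these $n$. In particular $\GW(\theta_n)$ does not depend on $n$. We may thus compute each of its coefficients with $n$ as large as Proposition \ref{prop:GW} requires, and we find $\GW(\theta_n)=\GW_k(\fd;u)$. \qed

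\subsection{Proof of Theorem \ref{thm:main}}
The simple $J$--holomorphic curves are embedded and disjoint, so every connected non-constant stable map to $M$ covers exactly one of them, say $\Sigma$. By super-rigidity the pull-back of $\fd_\Sigma$ by such a cover is injective. By \cite[Theorem 1.2]{Zin}, the covers of $\Sigma$ of given degree and genus form an open and closed subset of the moduli space, whose contribution to the Gromov--Witten invariant is the integral of $e(\Ob)$. Exponentiating, the disconnected Gromov--Witten series of $M$ is
\[
\prod_\Sigma\Big(1+\sum_{k\geq1}\GW_k(\fd_\Sigma;u)\,t^{k[\Sigma]}\Big).
\]
Only finitely many terms contribute to each class $\nu$. Comparing with \eqref{eqn:PT} and using Theorem \ref{thm:local} proves (1).

A rational function of $q$ is determined by its expansion under $-q=e^{iu}$. So (2) follows from the deformation invariance of Gromov--Witten invariants. If $M$ is projective, its stable pair series is a rational function with the same expansion \cite{Par}, which proves (3). \qed

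\begin{exmp}
For $k=1$ we have $\GW_1(\fd;u)=\operatorname{sign}(\fd)\,(2\sin(u/2))^{2g-2}$; see \cite[Section 1.2]{Zin}. Hence
\[
W_1(\fd;q)=\operatorname{sign}(\fd)\,q^{1-g}(1+q)^{2g-2}.
\]
For a Dolbeault operator this says that $w_{1,d}=(-1)^d\chi(\Sym^d\Sigma)$, the familiar count of abelian vortices.
\end{exmp}

\end{document}
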